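# Parabolic implosion for generic germs tangent to the identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lavaurs-type theorem for every germ $P=\mathrm{Id}+v+O(\|x\|^3)$ of $(\mathbb C^2,0)$ whose quadratic part $v$ lies in an explicit Zariski open set. Nothing is assumed about the higher order terms, and the error after $n$ iterations is $O(\ln n/n)$. The theorems of Astorg–Boc Thaler and of Boc Thaler, which concern special maps with $v=(-z^2,w^2+bz^2)$ and $b>\frac14$, are particular cases. Their formula extends to all complex $b$ outside the main cardioid. As an application, every generic $v$ is the quadratic part of a polynomial map with a wandering domain whose orbits accumulate at the origin.

## 1. Introduction

A germ of $(\mathbb C^2,0)$ is tangent to the identity of order two if it has the form
$$P(x)=x+v(x)+O(\|x\|^3),\tag{1.1}$$
where $v\not\equiv0$ is a homogeneous quadratic vector field. An orbit starting near an attracting parabolic curve of $P$ may come very close to the origin and then leave along a repelling one. Parabolic implosion describes the limits of these long passages. It originates in the work of Lavaurs [L] on perturbations of one-variable maps. Perturbations in dimension two are treated in [BSU, Bi, ALR], and non-autonomous ones in [AB]. Implosion for the iterates of a single map is the mechanism behind the wandering domains of [ABDPR].

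Astorg and Boc Thaler [ABT, Main Theorem] established implosion for skew-products $(p(z),q(z,w))$ with $v=(-z^2,w^2+bz^2)$. They assume that $b>\frac14$ and that a cubic invariant $\beta_0$ is real. Boc Thaler [BT] kept this $v$ and both assumptions, but allowed $p$ to depend on $w$, provided that $p(0,w)\equiv0$ and $\partial_zp(0,w)\equiv1$. Both results thus concern a real one-parameter family of quadratic parts, and impose infinitely many conditions on the higher order terms. Here $v$ ranges over a Zariski open subset of the six-dimensional space of quadratic vector fields, and the higher order terms are arbitrary.

### 1.1. Saddle connections and parabolic implosion

A line through $0$ is a *characteristic direction* if $v$ is tangent to it. It is *non-degenerate* if it is spanned by a vector $e$ with $v(e)=e$. The eigenvalues of $dv_e$ are then $2$ and $1-\lambda$, where $-\lambda$ is Hakim's director. We call $e$ a *saddle* if $\operatorname{Re}\lambda>0$.

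**Definition 1.1.** A *saddle connection* of $v$ is a solution $\xi:(0,1)\to\mathbb C^2$ of $\xi'=v(\xi)$ such that
$$\lim_{u\to0}u\,\xi(u)=-e^\iota,\qquad \lim_{u\to1}(1-u)\,\xi(u)=e^o$$
for two saddles $e^\iota,e^o$, possibly equal. Their exponents are denoted by $\lambda^\iota,\lambda^o$.

We say that $v$ is *generic* if it has exactly three characteristic directions, all non-degenerate. This condition is Zariski open.

**Proposition 1.2.** *Every generic $v$ has a saddle connection.*

Trajectories of $v$ project to geodesics of an affine surface (Abate–Tovena [AT]), a viewpoint used by Buff and Raissy [BR] to construct spiral domains. In that language, Proposition 1.2 belongs to the theory of Delaunay decompositions of Veech and of Buff–Chéritat–Tahar [BCT, Theorem 1.6]. We claim no novelty for it, but include a direct proof.

Fix a saddle connection $\xi$. A solution that meets a characteristic line stays in it and has at most one pole. Hence $\xi$ and $\xi'$ are everywhere linearly independent. Write
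$$P=\exp(v)+v_3+O(\|x\|^4),$$
where $\exp(v)$ is the time-one map and $v_3$ is homogeneous cubic. Define functions $A,B$ on $(0,1)$ by
$$v_3(\xi)=A\,\xi'-B\,(u\xi)'.\tag{1.2}$$

We will see that near each endpoint, $A$ and $B$ are convergent series in complex powers of the distance $\delta$ to that endpoint. For such a function $f$, let $\operatorname{Res}f$ be the sum of the two coefficients of $\delta^{-1}$. Let $\operatorname{fp}\int f$ be Hadamard's finite part, computed termwise with the conventions $\int_0^\delta t^\mu dt=\delta^{\mu+1}/(\mu+1)$ for $\mu\ne-1$ and $\int_0^\delta t^{-1}dt=\ln\delta$. The Melnikov-type constants
$$\beta:=\operatorname{Res}(A-B),\quad \Gamma:=\operatorname{fp}\!\int_0^1(A-B),\quad \beta':=\operatorname{Res}B,\quad \Gamma':=\operatorname{fp}\!\int_0^1B$$
depend only on $\xi$ and the 3-jet of $P$.

A *sector* is a set $\{|\arg(W-R)|<\theta\}$ with $R>0$ and $0<\theta<\pi/4$. Powers and logarithms are principal, and $\epsilon_n:=\ln n/n$.

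**Main Theorem.** *Let $P$ be any germ of the form (1.1), and let $\xi$ be a saddle connection of $v$ (one exists if $v$ is generic). There are a sector $S$ and biholomorphic maps $\Psi^\iota,\Psi^o$, defined on neighborhoods of $S\times\{0\}$ and $(-S)\times\{0\}$ respectively, with the following properties.*

1. *The map $\Psi^\iota(\cdot,0)$ parametrizes a parabolic curve of $P$ tangent to $e^\iota$, and $\Psi^o(\cdot,0)$ parametrizes a parabolic curve of $P^{-1}$ tangent to $e^o$. Both conjugate $W\mapsto W+1$ to $P$.*

2. *Let $K\subset S$ be compact, and for $W,T\in\mathbb C$ put*
$$W':=W+n-T+\beta\ln n+\Gamma,\qquad T':=T+\beta'\ln n+\Gamma'.$$
*As $n\to\infty$, uniformly in $(W,T)$ such that $W\in K$ and $W'\in-K$,*
$$P^n\circ\Psi^\iota\big(W,\,T^{-\lambda^\iota}\big)=\Psi^o\Big(W'+O(\epsilon_n),\ \big(T'+O(\epsilon_n)\big)^{-\lambda^o}\Big).$$

*Given a neighborhood of the origin, $S$ can be chosen so that the intermediate iterates remain in it.*

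Taking $T=n+\beta\ln n-\sigma$ gives in the limit the Lavaurs map $\Psi^\iota(W,0)\mapsto\Psi^o(W+\sigma+\Gamma,0)$ between the two curves. The theorem also gives the transverse position of the exit point, which is needed in order to iterate outside the class of skew-products.

### 1.2. Generalized Lavaurs maps

The maps studied in [BT] are the holomorphic self-maps $P=(p,q)$ of $\mathbb C^2$ with
$$\begin{aligned}p&=z-z^2+\gamma(w)z^2+a_{3,0}z^3+O(z^4,z^3w),\qquad \gamma(w)=a_{2,1}w+O(w^2),\\ q&=w+w^2+bz^2+b_{0,3}w^3+b_{3,0}z^3+O(\|(z,w)\|^4).\end{aligned}\tag{1.3}$$
Those of [ABT] are the ones where $p$ does not depend on $w$.

Let $\mathcal B$ be the parabolic basin of $q_0:=q(0,\cdot)$. Normalize the Fatou coordinates of $q_0$ by $\phi^{\iota/o}(w)=-1/w+(1-b_{0,3})\log(\mp w)+o(1)$, and let $\psi^o$ be the entire extension of $(\phi^o)^{-1}$. Put $\omega:=1-b_{0,3}-a_{2,1}$. Let $\chi:\mathcal B\to\mathbb C$ be the solution of
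$$\chi\circ q_0=\chi+1-\gamma,\qquad \chi(w)=-1/w+\omega\log(-w)+o(1)\ \text{ along orbits}.\tag{1.4}$$
For skew-products, $\chi=\phi^\iota$.

**Theorem 1.3.** *Let $P$ be of the form (1.3), with $b\in\mathbb C$ outside the closed main cardioid $\{\mu/2-\mu^2/4:|\mu|\le1\}$. Let $c^2=b-\frac14$, $\alpha:=e^{\pi/c}$ and $\beta:=(\alpha-1)\omega$. Uniformly for $w$ in a compact subset of $\mathcal B$ and $\sigma:=n+\beta\ln n-(\alpha-1)/z$ in a compact subset of $\mathbb C$,*
$$P^n(z,w)=\Big(0,\ \psi^o\big(\phi^\iota(w)+(\alpha-1)\chi(w)+\sigma+\Gamma\big)\Big)+O(\epsilon_n),$$
*where $\Gamma$ is given by (5.2).*

To compare with the earlier results, suppose that $b>\frac14$, $c>0$, and that $\beta_0:=(\alpha-1)(1-a_{3,0})-\beta$ is real. Let $(n_k)$ be an increasing sequence of integers such that $\sigma_k:=n_{k+1}-\alpha n_k-\beta_0\ln n_k$ is bounded. Take $n=n_{k+1}-n_k$ and $z=p_0^{n_k}(z_0)$, where $p_0=p(\cdot,0)$ and $z_0$ lies in the parabolic basin of $p_0$. Then
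$$1/z=n_k+(1-a_{3,0})\ln n_k+\phi^\iota_{p_0}(z_0)+O(\epsilon_n),$$
so that
$$\sigma=\sigma_k+(1-\alpha)\phi^\iota_{p_0}(z_0)+\beta\ln(\alpha-1)+O(\epsilon_n).$$
We recover the renormalization theorems of [ABT] and [BT], with a rate of convergence. In general, $\alpha$ and $\beta_0$ need not be real, and the points $z$ need not lie on one orbit of $p_0$.

### 1.3. Existence of wandering domains

The wandering domains of [ABT] require a diophantine condition which confines $b$ to a countable set. Outside the class of skew-products there is no such restriction on the quadratic part.

**Theorem 1.4.** *Suppose that $v$ has a saddle connection, for instance that $v$ is generic. There is a polynomial map of the form (1.1), extending to an endomorphism of $\mathbb P^2$, with a wandering Fatou component whose orbits accumulate at the origin.*

This applies to $v=(-z^2,w^2+bz^2)$ for every complex $b\ne\frac14$. Unlike the examples of [ABT], these maps are not explicit, and we do not control their degree.

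### Structure of the paper

Proposition 1.2 is proved in Section 2. The maps $\Psi^{\iota/o}$ are built in Section 3, and Section 4 contains the proof of the Main Theorem. Theorems 1.3 and 1.4 are deduced from it in Sections 5 and 6.

## 2. Saddle connections

**Lemma 2.1.** *Let $e$ be non-degenerate, with $\lambda\notin(-\infty,0]$. There is a holomorphic map $E:\mathbb D(0,r)\to\mathbb C^2$, with $E(0)=-e$ and $\det(E(0),E'(0))\neq0$, such that $x=E(y)/s$ defines coordinates $(s,y)\in\mathbb C^*\times\mathbb D(0,r)$ on a cone around $\mathbb Ce$, in which*
$$v=\partial_s+\lambda\frac ys\,\partial_y .$$

*Proof.* Take linear coordinates $(z,w)$ with $e=(0,1)$, and let $t=z/w$. Along trajectories,
$$w'=w^2f(t),\qquad t'=-\lambda wt\,g(t),\tag{2.1}$$
where $f,g$ are polynomials and $f(0)=g(0)=1$. The linear equation $\lambda tg\sigma'+f\sigma=1$ has a regular singular point at $0$. Since $j\lambda+1\ne0$ for all $j\ge0$, it has a convergent power series solution, with $\sigma(0)=1$. Put
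$$s:=-\frac{\sigma(t)}w,\qquad y:=t\exp\int_0^t\Big(\frac1{g\sigma}-1\Big)\frac{dt}t .$$
Then $s'=1$, $y'=\lambda y/s$ and $x=-\sigma(t)(t,1)/s$. ∎

The coordinate $y$ may be multiplied by any non-zero constant.

*Proof of Proposition 1.2.* Choose linear coordinates in which $(1,0)$ is not characteristic, and write $v=(v_1,v_2)$. The form
$$\frac{v_2(t,1)\,dt}{t\,v_2(t,1)-v_1(t,1)}$$
has simple poles at the three characteristic directions, with residues $1/\lambda_j$, and has residue $-1$ at infinity. Hence the $\lambda_j$ are non-zero and $\sum1/\lambda_j=1$. In particular there is a saddle $e$.

The map $E$ attached to $e$ satisfies $\lambda yE'=E+v(E)$ on its disk of convergence. Characteristic lines are invariant under this equation, and the image of $E$ is not contained in a line. So $E(y)$ lies on no characteristic line when $y\ne0$. Thus the projection $[E]$ to $\mathbb P^1$ omits two values and takes a third only once. If $E$ were entire, $[E]$ would be rational by Picard's great theorem, and could not omit two values.

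After rescaling $y$, we may therefore assume that the radius of convergence is $1$ and that $y=1$ is a singular point. The solution $\xi(u):=E(u^\lambda)/u$ is holomorphic on $\{\operatorname{Re}u>0,\ |u^\lambda|<1\}$, which contains $(0,1)$, and it does not extend through $u=1$. A solution with initial value $x$ exists on a time disk of radius $c_0/\|x\|$, for some constant $c_0>0$. Hence
$$\|\xi(u)\|\ge c_0/(1-u)\qquad(0<u<1).\tag{2.2}$$

**Claim.** *Every accumulation point of $[\xi(u)]$ as $u\to1$ is characteristic.*

The argument is a version of Veech's lemma on immersed disks (see [DFG]). Suppose that $[\xi(1-\delta_k)]$ tends to a non-characteristic direction, with $\delta_k\to0$. The solutions $\xi_k(u):=\delta_k\xi(1+\delta_ku)$ are eventually defined on each compact subset of $\mathbb H:=\{\operatorname{Re}(\lambda u)<0\}$. The maps $[\xi_k]$ omit three values, so we may assume that they converge on $\mathbb H$.

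The spherical derivative of $[\xi_k]$ is $\|\xi_k\|\,\Delta([\xi_k])$, where $\Delta([x]):=|\det(x,v(x))|/\|x\|^3$ vanishes only at the characteristic directions. By (2.2) this derivative is bounded below at $u=-1$, so the limit map is not constant. By Hurwitz's theorem it omits the characteristic directions. Consequently $\|\xi_k\|$ is locally bounded, and a subsequence of $(\xi_k)$ converges to a solution $\xi_\infty$ on $\mathbb H$.

The map $(\mu,\nu)\mapsto\mu\,\xi_\infty(-1+\nu)$ is a local biholomorphism at $(1,0)$. By uniqueness of solutions, there are $\mu_k\to1$ and $\nu_k\to0$ such that
$$\xi_k(u)=\mu_k\,\xi_\infty\big(-1+\nu_k+\mu_k(u+1)\big).$$
For large $k$, the right side is defined for all real $u\le-1$. The left side blows up at $u=-1/\delta_k$. This contradiction proves the Claim.

The accumulation set is connected, so $[\xi(u)]$ converges to a characteristic direction $[e']$, with exponent $\lambda'$. Use (2.1) at $e'$. We have $1/w\to0$ and $(1/w)'\to-1$, so $(1-u)\xi(u)\to e'$. Moreover $t'/t=-(\lambda'+o(1))/(1-u)$ and $t\to0$, which forces $\operatorname{Re}\lambda'\ge0$. Lemma 2.1 now applies at $e'$ and gives $y=C(1-u)^{\lambda'}$ along $\xi$, with $C\neq0$. Since $y\to0$, we conclude that $\operatorname{Re}\lambda'>0$. ∎

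## 3. Fatou coordinates and error terms

Fix $P$ and $\xi$, write $\lambda=\lambda^\iota$, and apply Lemma 2.1 to $e^\iota$. For small $u$ we have $s=u$ and $y=Cu^\lambda$ along $\xi$, with $C\ne0$. We normalize $y$ so that
$$\xi(u)=E(u^\lambda)/u.\tag{3.1}$$

We work on $D=S_0\times\mathbb D(0,r)$, where $S_0$ is a sector and $r<1$, and we shrink $D$ finitely many times without mention. By Cauchy's estimates, a holomorphic $O(s^{-k})$ then has $s$-derivative $O(s^{-k-1})$ and $y$-derivative $O(s^{-k})$. By the Schwarz lemma, it is $O(y^js^{-k})$ if it vanishes to order $j$ on $y=0$.

### 3.1. Straightening the parabolic curve

The functions $s$ and $y$ are homogeneous in $x$, of degrees $-1$ and $0$. Therefore $P$ takes the form
$$s_1=s+1+\frac{a(y)}s+O(s^{-2}),\qquad y_1=y\Big(1+\frac1s\Big)^{\lambda}+\frac{d(y)}{s^2}+O(s^{-3}),$$
with $a,d$ holomorphic.

We use the following theorem of Écalle and Hakim ([E, H], see also [AR]). *If $e=(0,1)$ is non-degenerate and its director is not a non-negative integer, then $P$ has a parabolic curve which is a forward invariant holomorphic graph $z=\zeta_2w^2+O(w^3)$ over a petal $\{|w+r_0|<r_0\}$.*

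In our coordinates, this curve contains an invariant graph $y=\eta(s)=\eta_1/s+O(s^{-2})$ over $S_0$. **From now on $y$ stands for $y-\eta(s)$.** We have
$$\eta(s)(1+1/s)^\lambda-\eta(s_1)=(1+\lambda)\eta_1s^{-2}+O(s^{-3}),$$
so $P$ keeps the same form. As $\{y=0\}$ is now invariant,
$$s_1=s+1+\frac{a(y)}s+O(s^{-2}),\qquad y_1=y\Big(1+\frac1s\Big)^{\lambda}\Big(1+\frac{\tilde d(y)}{s^2}+O(s^{-3})\Big).\tag{3.2}$$
We may assume that $|s_1-s-1|<\frac12\sin\theta$, where $\theta$ is the angle of $S_0$. Then $s_1\in S_0$, and $|s_i|\asymp|s|+i$ along an orbit as long as it stays in $D$.

### 3.2. Correcting the errors

**Lemma 3.1.** *Let $k\in\{1,2\}$ and $m:=\lceil k/\operatorname{Re}\lambda\rceil$. Let $\mu=1+O(s^{-2})$ and $\rho=O(s^{-k-1})$ be holomorphic on $D$. There is a function $h=\sum_{j<m}h_j(s)y^j$, with $h_j=O(s^{-k})$, such that*
$$\rho+\mu\cdot(h\circ P)-h=O(y^ms^{-k-1}).$$

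*Proof.* Suppose that $\rho=\rho_j(s)y^j+O(y^{j+1}s^{-k-1})$ for some $j<m$, so that $j\operatorname{Re}\lambda<k$. Let $f(s):=s_1(s,0)$, and let $\mu_j(s)$ be the value of $\mu\,(y_1/y)^j$ at $y=0$. By (3.2), $\mu_j=(f(s)/s)^{j\lambda}(1+O(s^{-2}))$. Put
$$h_j(s):=\sum_{i\ge0}\rho_j(f^i(s))\prod_{l<i}\mu_j(f^l(s)).$$
The $i$-th term is $O\big((|s|+i)^{-k-1+j\operatorname{Re}\lambda}\,|s|^{-j\operatorname{Re}\lambda}\big)$. So the series converges, $h_j=O(s^{-k})$, and $h_j=\rho_j+\mu_j\cdot(h_j\circ f)$.

It follows that
$$\rho+y^j\big(\mu\,(y_1/y)^j\,h_j(s_1)-h_j(s)\big)$$
vanishes to order $j+1$ on $y=0$. This function is still $O(s^{-k-1})$, because $\mu(y_1/y)^j=1+O(1/s)$ and $h_j'=O(s^{-k-1})$. We replace $\rho$ by it and conclude by induction on $j$. ∎

The multivalued function $sy^{-1/\lambda}$ is a first integral of $v$. Under $P$ it is multiplied by the single-valued function
$$\mu:=\frac{s_1}s\Big(\frac{y_1}y\Big)^{-1/\lambda}=1+\frac{g(y)}{s^2}+O(s^{-3}),\qquad g:=a-\tilde d/\lambda .$$
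Write $a=\sum a_jy^j$ and $g=\sum g_jy^j$. Let $\kappa:=g_{1/\lambda}$ if $1/\lambda$ is an integer, and $\kappa:=0$ otherwise. Define
$$G(y):=\sum_{j\lambda\ne1}\frac{g_jy^j}{j\lambda-1},\qquad H_0:=1-\frac{G(y)+\kappa y^{1/\lambda}\log s}{s},\qquad \phi_0:=s-a_0\log s-\sum_{j\ge1}\frac{a_jy^j}{j\lambda}.$$

By (3.2), $\phi_0\circ P-\phi_0-1=O(s^{-2})$. The identities
$$\lambda yG'-G=g-\kappa y^{1/\lambda},\qquad \mu\,\kappa y_1^{1/\lambda}/s_1=\kappa y^{1/\lambda}/s$$
give likewise $\mu\cdot(H_0\circ P)-H_0=O(s^{-3})$. Apply Lemma 3.1 to the first error with multiplier $1$ and $k=1$, and to the second with multiplier $\mu$ and $k=2$. Adding the corrections, we obtain
$$\phi=\phi_0+O(s^{-1}),\qquad H=H_0+O(s^{-2}).$$
Finally, put $Y:=y\,(sH)^{-\lambda}$. Since $(Y\circ P)/Y=(\mu\cdot(H\circ P)/H)^{-\lambda}$, we have proved the following.

**Proposition 3.2 (Almost translation property).** *On $D$,*
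$$\phi\circ P=\phi+1+O\big(|y|^{1/\operatorname{Re}\lambda}|s|^{-2}\big),\qquad Y\circ P=Y\cdot\Big(1+O\big(|y|^{2/\operatorname{Re}\lambda}|s|^{-3}\big)\Big).$$

### 3.3. Incoming and outgoing charts

On $y=0$ we have $\partial_s\phi=1+O(1/s)$, so $\phi(\cdot,0)$ is injective on the convex set $S_0$. Its image contains a sector $S$, by Rouché's theorem. Moreover $Y=0$ and $\partial_yY\ne0$ on $y=0$. We may thus define
$$\Psi^\iota:=(\phi,Y)^{-1}$$
near $S\times\{0\}$, regarded as a map into $\mathbb C^2$.

For the outgoing chart we reverse time. The germ
$$P^*(x):=-P^{-1}(-x)=\exp(v)(x)-v_3(x)+O(\|x\|^4)$$
has quadratic part $v$, and $\xi^*(u):=-\xi(1-u)$ is a saddle connection from $e^o$ to $e^\iota$. Let $\Psi^*$ be the incoming chart of $(P^*,\xi^*)$. After shrinking $S$, put
$$\Psi^o(W,Y):=-\Psi^*(-W,Y).$$
Part (1) of the Main Theorem follows from Proposition 3.2 at $y=0$.

**Remark 3.3.** If $P$ preserves the lines $\mathbb Ce^\iota$ and $\mathbb Ce^o$, we take $\eta=0$. Among such maps with a fixed $v$, all the estimates above are locally uniform in $P$, for the topology of uniform convergence on a fixed ball. The series of Lemma 3.1 then converge uniformly in $P$. Hence one sector $S$ serves for all nearby maps, and the charts depend continuously on $P$.

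## 4. Proof of the Main Theorem

As in [ABDPR, ABT], we cut the orbit into three parts. In the middle part we use the flow-box coordinates
$$X(s,T):=\frac1T\,\xi\Big(\frac sT\Big),$$
in which $v=\partial_s$. The map $X$ is a local biholomorphism near every point $(u,1)$ with $0<u<1$. It satisfies $X(s,T)=n^{-1}X(s/n,T/n)$, and (1.2) reads
$$v_3(X)=\frac{A(s/T)\,\partial_sX+B(s/T)\,\partial_TX}{T}.\tag{4.1}$$

**Notation.** Let $W$ lie in a compact subset of $S$, let $T=n+O(\ln n)$, and put $x_j:=P^j\circ\Psi^\iota(W,T^{-\lambda})$. All estimates are uniform in such $(W,T)$.

### 4.1. Entering the eggbeater

For small $u>0$, put
$$\mathcal A(u):=a_0\ln u+\sum_{j\ge1}\frac{a_ju^{j\lambda}}{j\lambda},\qquad \mathcal G(u):=\kappa\ln u+\frac{G(u^\lambda)}u-\frac{\eta_1}\lambda\,u^{-\lambda-1}.$$
Neither expansion contains a constant term.

**Lemma 4.1.** *There is $u_0>0$ such that, for fixed $u\in(0,u_0]$ and $j=un+O(1)$,*
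$$x_j=X\big(W+j+a_0\ln n+\mathcal A(u)+O(\epsilon_n),\ \ T+\kappa\ln n+\mathcal G(u)+O(\epsilon_n)\big).$$

*Proof.* We may assume that $|H-1|<\frac12$ and $|y_1|\le2|y|$ on $D$. We show by induction on $i\le j$ that $x_i=(s_i,y_i)$ lies in $D$ and that $Y(x_i)=\tau_i^{-\lambda}$, with $\tau_0=T$ and $|\tau_i-n|<n/2$.

As long as this holds,
$$y_i=\big(s_iH(x_i)/\tau_i\big)^\lambda,\qquad\text{so}\qquad |y_i|\le C\,(|s_i|/n)^{\operatorname{Re}\lambda},\tag{4.2}$$
where $C$ depends only on $\lambda$. For large $n$ we have $|s_i|\le3u_0n$. If $u_0$ satisfies $2C(3u_0)^{\operatorname{Re}\lambda}<r$, it follows that $x_{i+1}\in D$. Proposition 3.2 and (4.2) then give
$$|\phi(x_{i+1})-\phi(x_i)-1|+|\tau_{i+1}-\tau_i|=O\Big(\frac1{n|s_i|}\Big).$$
Since $|s_i|\asymp i+1$, these errors add up to $O(\epsilon_n)$. This closes the induction and proves
$$\phi(x_j)=W+j+O(\epsilon_n),\qquad\tau_j=T+O(\epsilon_n).$$

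The formula for $\phi_0$ first gives $s_j=un+O(\ln n)$. Thus $H(x_j)=1+O(\epsilon_n)$, and $y_j=u^\lambda+O(\epsilon_n)$ by (4.2). Substituting back into $\phi_0$, we get
$$s_j=W+j+a_0\ln n+\mathcal A(u)+O(\epsilon_n).$$
Put $\tilde T:=\tau_j/H(x_j)$, so that $y_j=(s_j/\tilde T)^\lambda$. The formula for $H_0$ gives
$$\tilde T=\tau_j+\frac{\tilde T}{s_j}G(y_j)+\kappa\log s_j+O(1/n)=T+\frac{G(u^\lambda)}u+\kappa\ln(un)+O(\epsilon_n).$$

It remains to undo the straightening. The original second coordinate of $x_j$ is $y_j+\eta(s_j)=(s_j/\hat T)^\lambda$, where
$$\hat T:=\tilde T\Big(1+\frac{\eta(s_j)}{y_j}\Big)^{-1/\lambda}=\tilde T-\frac{\eta_1}\lambda u^{-\lambda-1}+O(\epsilon_n).$$
By (3.1), $x_j=X(s_j,\hat T)$. ∎

### 4.2. Passing through the eggbeater

**Lemma 4.2.** *Fix $0<u<u'<1$. If $s=un+O(\ln n)$, $T=n+O(\ln n)$ and $l=(u'-u)n+O(1)$, then*
$$P^l(X(s,T))=X\Big(s+l+\int_u^{u'}\!A+O(\epsilon_n),\ \ T+\int_u^{u'}\!B+O(\epsilon_n)\Big).$$

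*Proof.* When $(s/n,T/n)$ is close to $[u,u']\times\{1\}$, we have
$$P(X(s,T))=X(s+1,T)+v_3(X(s,T))+O(n^{-4}).$$
Rescale by $n$, apply a local inverse of $X$, and use (4.1). This shows that $P$ lifts to a holomorphic map
$$(s,T)\mapsto\Big(s+1+\frac{A(s/T)}T+O(n^{-2}),\ \ T+\frac{B(s/T)}T+O(n^{-2})\Big).$$
By induction, its $i$-th iterate is $(s+i,T)+O(1)$ for $i\le l$. The increments at step $i$ are therefore $1+\frac1nA(u+\frac in)$ and $\frac1nB(u+\frac in)$, up to $O(\epsilon_n/n)$. Summing them gives Riemann sums for the two integrals. ∎

For an interval $J$ with exactly one endpoint in $\{0,1\}$, write
$$I_n^J(f):=r_J(f)\ln n+\operatorname{fp}\!\int_Jf,$$
where $r_J(f)$ is the coefficient of $\delta^{-1}$ at that endpoint.

**Proposition 4.3.** *For small $u>0$ we have $A=\mathcal A'$ and $B=\mathcal G'$. For $j=n/2+O(1)$,*
$$x_j=X\Big(W+j+I_n^{[0,1/2]}(A)+O(\epsilon_n),\ \ T+I_n^{[0,1/2]}(B)+O(\epsilon_n)\Big),$$
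*and both arguments of $X$ depend holomorphically on $(W,T)$.*

*Proof.* Let $u<u'\le u_0$. We can compute $x_{\lfloor u'n\rfloor}$ by Lemma 4.1 at $u'$, or by Lemma 4.1 at $u$ followed by Lemma 4.2. Since $X$ is injective near $(u',1)$, the two results agree. Letting $n\to\infty$ gives
$$\mathcal A(u')-\mathcal A(u)=\int_u^{u'}A,\qquad\mathcal G(u')-\mathcal G(u)=\int_u^{u'}B.$$
So $A$ and $B$ have expansions of the announced type, in which the coefficients of $1/u$ are $a_0$ and $\kappa$. Moreover $\mathcal A(u)=\operatorname{fp}\int_0^uA$ and $\mathcal G(u)=\operatorname{fp}\int_0^uB$. The formula for $x_j$ now follows from Lemma 4.1 and Lemma 4.2 with $u'=\frac12$. All the lifts used are holomorphic. ∎

### 4.3. Exiting the eggbeater

Substituting $(P^*,\xi^*)$ into (1.2) and into the definition of $X$, we find
$$A^*(u)=(A-B)(1-u),\qquad B^*(u)=-B(1-u),\qquad -X^*(s,T)=X(T-s,T).$$
Proposition 4.3 for $(P^*,\xi^*)$ thus gives the expansions of $A$ and $B$ at $u=1$, together with the following statement.

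**Lemma 4.4.** *Let $W^o$ lie in a compact subset of $-S$, let $T^o=n+O(\ln n)$ and let $l=n/2+O(1)$. Then*
$$P^{-l}\circ\Psi^o\big(W^o,(T^o)^{-\lambda^o}\big)=X(\check s,\check T),$$
*where $(\check s,\check T)$ depends holomorphically on $(W^o,T^o)$ and*
$$\check s-\check T=W^o-l-I_n^{[1/2,1]}(A-B)+O(\epsilon_n),\qquad \check T=T^o-I_n^{[1/2,1]}(B)+O(\epsilon_n).$$

### 4.4. Conclusion

Let $W\in K$ and $W'\in-K$. Then both $T$ and $T'$ are $n+O(\ln n)$. Put $j=\lfloor n/2\rfloor$ and $l=n-j$, and write $x_j=X(\hat s,\hat T)$ as in Proposition 4.3.

Let $(W^o,T^o)$ range over a closed bidisk of small fixed radius centered at $(W',T')$. By Proposition 4.3, Lemma 4.4 and the definition of the four constants,
$$(\check s-\check T,\ \check T)-(\hat s-\hat T,\ \hat T)=(W^o-W',\ T^o-T')+O(\epsilon_n).$$
By Brouwer's fixed point theorem, the left side vanishes at some point $(W^o,T^o)=(W',T')+O(\epsilon_n)$. For this point,
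$$x_j=P^{-l}\circ\Psi^o\big(W^o,(T^o)^{-\lambda^o}\big).$$
Applying $P^l$ proves part (2).

Each intermediate iterate lies in $D$, or in its outgoing analogue, or has norm $O(1/n)$. The first two sets lie in any given neighborhood of $0$ once the vertices of the sectors are large enough. This completes the proof of the Main Theorem. ∎

## 5. Proof of Theorem 1.3

Here $v=(-z^2,w^2+bz^2)$, and $e=(0,1)$ is a saddle with $\lambda=1$.

### 5.1. The saddle connection

We have $b=\mu/2-\mu^2/4$ exactly when $\mu=1\pm2ic$. So the hypothesis on $b$ says that $|1\pm2ic|>1$, that is, $c\ne0$ and $|\operatorname{Im}(\pi/c)|<\pi$. Put $Z_0:=1/(\alpha-1)$ and $L:=\log(1+u/Z_0)$, so that $L(0)=0$ and $L(1)=\pi/c$. Define
$$z:=\frac1{u+Z_0},\qquad m:=-\frac12-c\cot(cL),\qquad\xi:=(z,zm).\tag{5.1}$$
Differentiation shows that $\xi'=v(\xi)$.

If $c$ is real then $L$ is strictly monotone, and otherwise $\operatorname{Im}L$ is. Hence $cL\notin\pi\mathbb Z$ for $0<u<1$. The second component of $\xi$ is equivalent to $-1/u$ at $0$ and to $1/(1-u)$ at $1$. So $\xi$ is a saddle connection from $e$ to itself.

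### 5.2. The constants

Subtracting $\frac12dv\cdot v$ from the cubic part of $P$ gives
$$v_3=\big((a_{3,0}-1)z^3+a_{2,1}z^2w,\ \ (b_{0,3}-1)w^3-bz^2w+(b_{3,0}+b)z^3\big).$$
At the point $(z,w)=X(s,T)$ we have $1/z=s+Z_0T$, and $w/z$ is the value of $m$ at $L=\log\frac{s+Z_0T}{Z_0T}$. Let $Q:=dm/dL=m^2+m+b$. Differentiating these two relations along $v_3$ at $T=1$, we obtain from (4.1)
$$A+Z_0B=z\,(1-a_{3,0}-a_{2,1}m),$$
$$Q\cdot\big(z(A+Z_0B)-B\big)=z^2\big((b_{0,3}-1)m^3-a_{2,1}m^2+(1-a_{3,0}-b)m+b_{3,0}+b\big).$$
Euclidean division by $Q$ then gives
$$B=z^2\Big(1-a_{3,0}-\omega+\omega m-\frac{r_1m+r_0}Q\Big),$$
where the constants $r_0,r_1$ satisfy
$$\frac{r_0-r_1}{2b}=\Theta:=b_{0,3}+\frac{a_{3,0}-b_{0,3}+b_{3,0}+(b-1)a_{2,1}}{2b}.$$

We have $z^2du=(\alpha-1)e^{-L}dL$, and
$$\frac d{dL}\frac{e^{-L}}Q=-2e^{-L}\,\frac{m+1}Q,\qquad\frac d{dL}\frac{me^{-L}}Q=e^{-L}\Big(\frac{2b}Q-1\Big).$$
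Since $1/Q$ and $m/Q$ vanish at both endpoints,
$$\int_0^1\frac{z^2}Q\,du=-\int_0^1\frac{z^2m}Q\,du=\frac1{2b}\int_0^1z^2du=\frac{(\alpha-1)^2}{2b\alpha}.$$
Now $A-B=(A+Z_0B)-\frac\alpha{\alpha-1}B$, with $z(0)=\alpha-1$ and $z(1)=(\alpha-1)/\alpha$. It follows that $\operatorname{Res}(A-B)=(\alpha-1)\omega$ and
$$\Gamma=(1-a_{3,0})\frac\pi c+(\alpha-1)(\Theta+\omega+a_{3,0}-1)-\operatorname{fp}\!\int_0^1\Big(a_{2,1}+\frac{\alpha\omega}{\alpha-1}z\Big)zm\,du.\tag{5.2}$$

### 5.3. The charts

The line $z=0$ is invariant, so $\eta=0$, and $s=-1/w$ on this line. The functional equations and asymptotics of Section 3 identify $\phi(0,w)=\phi^\iota(w)$ and $\Psi^o(W,0)=(0,\psi^o(W))$.

By (3.1), $y=s/T$ at the point $X(s,T)$. Analytic continuation gives $s/y=(\alpha-1)(1/z-s)$ on the whole cone. Since
$$1/p=1/z+1-\gamma(w)+O(z),\tag{5.3}$$
the multiplier $\mu$ of Section 3.2 equals $1$ on $y=0$. Hence $g_0=0$ and $G=O(y^2)$, and the correction $h_0$ to $H_0$ vanishes. For fixed $w$, therefore,
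$$\frac1Y=\frac{sH}y=(\alpha-1)\Big(\frac1z-\tilde\chi(w)\Big)+O(z),\qquad\tilde\chi=s+\frac{\kappa}{\alpha-1}\log s+O(1/s),$$
where $s=-1/w$ in the last formula.

By Proposition 3.2, $1/Y$ is invariant under $P$ up to $O(z)$. Together with (5.3), this gives $\tilde\chi\circ q_0=\tilde\chi+1-\gamma$. Comparing the coefficients of $1/s$ yields $\kappa=-(\alpha-1)\omega$. So $\tilde\chi$ extends to the unique solution $\chi$ of (1.4).

Now let $(z,w)$ be as in the theorem, so that $z=O(1/n)$. Fix an integer $k$, large in terms of the two compact sets. By (1.4) and (5.3), $P^k(z,w)=\Psi^\iota(W,1/T)$ with
$$W=\phi^\iota(w)+k+O(1/n),\qquad T=(\alpha-1)\big(1/z-\chi(w)\big)+O(1/n).$$
Apply the Main Theorem with $n-2k$ in place of $n$. We find
$$W'=\phi^\iota(w)+(\alpha-1)\chi(w)+\sigma+\Gamma-k+O(1/n).$$
By the choice of $k$, both $W$ and $-W'$ lie in a compact subset of $S$. Hence $P^{n-k}(z,w)=(0,\psi^o(W'))+O(\epsilon_n)$, and applying $P^k$ finishes the proof. ∎

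## 6. Wandering domains

We prove Theorem 1.4. Trapping orbits near an attracting fixed point of a renormalization limit is the method of [ABDPR]. Prescribing returns by approximation is a familiar device in transcendental dynamics, see [FS]. In our setting only finitely many Taylor coefficients have to be prescribed, which is why a polynomial map suffices.

Let $\xi_0$ be a saddle connection from $e_0$ to $e_1$. Then $\xi_1:=\xi_0^*$ goes from $e_1$ to $e_0$. Let $\lambda_i$ be the exponent of $e_i$.

Let $\mathcal F$ be the class of maps that preserve the lines $\mathbb Ce_0$ and $\mathbb Ce_1$ and have the same 3-jet as $\exp(v)$. For such maps $v_3=0$, so $\beta=\Gamma=\beta'=\Gamma'=0$ for both connections. Let $\Psi_i^{\iota/o}$ be the charts associated with $\xi_i$.

Put $f_i(\zeta):=\sqrt8\,(\zeta-c_i\zeta^3)$, where $c_0=\frac13$ and $c_1$ is chosen so that $f_1(f_0(1))=1$. Since $f_0'(1)=0$, there are disks $\Delta_0\ni1$ and $\Delta_1\ni f_0(1)$ with
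$$f_i(\Delta_i)\Subset\Delta_{1-i}\qquad(i=0,1).$$
Fix an integer $M$ such that $M\min(\frac12,\operatorname{Re}\lambda_i)\ge2+\operatorname{Re}\lambda_i$ for $i=0,1$.

### 6.1. A criterion

**Proposition 6.1.** *Let $P\in\mathcal F$ be a polynomial map extending to an endomorphism of $\mathbb P^2$. Let $N,\ell_0,\ell_1$ be positive integers with $N-1\in S$. Suppose that, for $i=0,1$ and $(x,Y)$ near $0$,*
$$(\Psi^\iota_{1-i})^{-1}\circ P^{\ell_i}\circ\Psi_i^o\Big(-N+\tfrac i2+x,\ Y\Big)=\Big(N+\tfrac{1-i}2,\ \ Y\,(2+2c_ix^3)^{-\lambda_{1-i}}\Big)+O(\|(x,Y)\|^M).\tag{6.1}$$
*Then $P$ has a wandering Fatou component whose orbits accumulate at the origin.*

*Proof.* Let $n_k:=2^k$, and let $i\in\{0,1\}$ be the parity of $k$. For large $k$, define the domain
$$U_k:=\Big\{\Psi_i^\iota\Big(N+\tfrac i2+\delta,\ \big(n_k-\zeta n_k^{-1/2}\big)^{-\lambda_i}\Big):\ |\delta|<1/n_k,\ \zeta\in\Delta_i\Big\}.$$
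By the Main Theorem, $P^{n_k-2N}$ sends the point with parameters $(\delta,\zeta)$ to $\Psi_i^o(-N+\frac i2+x,\ \tau^{-\lambda_{1-i}})$, where
$$x=\zeta n_k^{-1/2}+O(\epsilon_{n_k}),\qquad\tau=n_k-\zeta n_k^{-1/2}+O(\epsilon_{n_k}).$$
Here the rate of convergence matters: we use that $\epsilon_n=o(n^{-1/2})$.

By the choice of $M$, the error in (6.1) at this point is $O(n_k^{-2-\operatorname{Re}\lambda_{1-i}})$. After $\ell_i$ more iterations, we therefore reach $\Psi_{1-i}^\iota(N+\frac{1-i}2+O(n_k^{-2}),\ \hat\tau^{-\lambda_{1-i}})$, where
$$\hat\tau=\tau\,(2+2c_ix^3)\big(1+O(n_k^{-2})\big)=n_{k+1}-\big(f_i(\zeta)+o(1)\big)\,n_{k+1}^{-1/2}.$$
Hence there is $k_0$ such that $P^{n_k-2N+\ell_i}(U_k)\subset U_{k+1}$ for all $k\ge k_0$.

All intermediate iterates are uniformly bounded, so $U_{k_0}$ lies in a Fatou component $\Omega$. Let $m_k$ be the time at which $U_{k_0}$ arrives in $U_{2k}$. Then $P^{m_k}$ converges on $U_{k_0}$ to the constant $x_*:=\Psi_0^\iota(N,0)$. The iterates at the midpoints of the passages converge to $0$. By normality and the identity principle, both limits hold on all of $\Omega$.

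Suppose that $P^a(\Omega)$ and $P^{a+l}(\Omega)$ lie in the same Fatou component for some $l\ge1$. Since $P$ is open, $P^{m_k-a}\to x_*$ on that component. Evaluating on $P^{a+l}(\Omega)$ gives $P^l(x_*)=x_*$. This is impossible, because $x_*\neq0$ and its orbit tends to $0$. ∎

### 6.2. Construction of the map

It remains to find a polynomial map satisfying (6.1). Choose linear coordinates in which $\mathbb Ce_0=\{z=0\}$ and, if $e_1\ne e_0$, $\mathbb Ce_1=\{w=0\}$. Let $V$ be a small closed ball centered at $0$, near which $\exp(v)$ is defined and injective. By Remark 3.3, we can fix $S$ and a large $N$ that serve for all maps in $\mathcal F$ close to $\exp(v)$ on $V$.

**A model family.** For $\exp(v)$ itself, $\Psi_i^o(W,0)=-e_{1-i}/W$. So the orbit of $\Psi_i^o(-N+\frac i2,0)$ consists of the points $e_{1-i}/(N-\frac i2-j)$, and it leaves $V$. We choose the radius of $V$ so that none of these points lies on $\partial V$. Let $p_i$ be the first of them outside $V$, reached after $\ell_i-1$ steps. The shift by $\frac i2$ ensures that $p_0\ne p_1$, even when $e_0=e_1$.

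Let $\mathcal J$ be the finite-dimensional space of pairs $t=(t_0,t_1)$ of polynomial maps of $(x,Y)$, of degree less than $M$, whose second components are divisible by $Y$. Let $\mathbb B\subset\mathcal J$ be a small closed ball centered at $0$. Take small closed balls $V_i$ centered at $p_i$, such that $V,V_0,V_1$ are disjoint and each $V_i$ meets only one coordinate axis.

For $t\in\mathbb B$, define a holomorphic map $F_t$ near $V\cup V_0\cup V_1$ as follows. Near $V$, put $F_t=\exp(v)$. Near $V_i$, require that (6.1) hold for $F_t$ with error term exactly $t_i(x,Y)$. This determines $F_t$, because $\exp(v)^{\ell_i-1}\circ\Psi_i^o$ is a local biholomorphism. The map $F_t$ belongs to $\mathcal F$ and depends holomorphically on $t$.

**Approximation.** A union of three disjoint closed balls is polynomially convex (Kallin [K]), and hence so is $\mathbb B\times(V\cup V_0\cup V_1)$. Write $F_t=(zF_t^1,\,wF_t^2)$, omitting the factor $w$ if $e_0=e_1$. By the Oka–Weil theorem, $F^1_t$ and $F^2_t$ can be uniformly approximated on this set by polynomials in $(t,z,w)$.

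By Cauchy's estimates, a small polynomial correction restores their Taylor coefficients of order at most $3$ at $(z,w)=0$. Finally, add $\varepsilon(z^d,w^d)$ to the resulting map, with $d>3$ larger than its degree and then $\varepsilon\ne0$ small. We obtain a continuous family of polynomial maps $P_t\in\mathcal F$, each extending to an endomorphism of $\mathbb P^2$, and as close as we wish to $F_t$ uniformly in $t\in\mathbb B$.

**Choice of the parameter.** Let $\mathcal E(t)$ be the pair of Taylor polynomials of order $M-1$ of the error terms in (6.1) for $P_t$, computed in the charts of $P_t$. Since $P_t$ preserves the two lines, $\mathcal E(t)\in\mathcal J$. For the family $F_t$, the same construction returns $t$.

By Remark 3.3 and Cauchy's estimates, $\mathcal E:\mathbb B\to\mathcal J$ is continuous, and it is as close as we wish to the identity. By Brouwer's theorem, $\mathcal E(t)=0$ for some $t\in\mathbb B$. The map $P_t$ then satisfies (6.1), and Theorem 1.4 follows from Proposition 6.1. ∎
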